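\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Bs}{Bs}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\Fp}{\bar{\mathbb F}_p}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{conj}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}

\title[Nonvanishing in numerical dimension one]{Nonvanishing in numerical dimension one over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

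\begin{document}

\begin{abstract}
We prove the nonvanishing conjecture in numerical dimension one for non-uniruled varieties of any dimension over $\Fp$. There is no restriction on $p$ or on the singularities. Over other algebraically closed fields of positive characteristic we obtain a numerical version. One ingredient is a lower bound for Seshadri constants at very general points in positive characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{The nonvanishing conjecture}
Let $X$ be a normal projective variety of dimension $n$ over an algebraically closed field $k$, and let $L$ be a nef $\Q$-Cartier divisor on it. The numerical dimension of $L$ is
\[
\nu(L)=\max\{\,i \mid L^i\cdot A^{n-i}>0\,\}
\]
where $A$ is any ample divisor. It is an upper bound for the Kodaira dimension $\kappa(L)$. The abundance conjecture predicts equality for log canonical divisors, and its first step is the following.

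\begin{conj}[Nonvanishing]\label{conj}
Let $(X,B)$ be a projective lc pair where $B$ is a $\Q$-boundary. If $K_X+B$ is nef, then $\kappa(K_X+B)\ge 0$.
\end{conj}

Statements of this kind drive the classification theory in characteristic $p$. For instance, Birkar, Chen and Zhang \cite{BCZ} deduce Iitaka's conjecture for $3$-folds over $\Fp$, $p>5$, from special cases of nonvanishing and abundance.

For $3$-folds in characteristic $p>3$, Conjecture \ref{conj} is due to Xu and Zhang \cite{XZ}, Witaszek \cite{Wi}, and Z.~Xu \cite{Xu}. The last open case of abundance for such $3$-folds was $\nu=1$. It is treated in \cite{O2}, and in \cite{BWX} for $p>42$; see also \cite{Du}. These works depend on the $3$-dimensional minimal model program or on the shape of the Riemann--Roch formula in dimension three. In characteristic zero, Lazi\'c and Peternell \cite{LP} proved nonvanishing for minimal varieties with $\nu=1$ and $\chi(\OO_X)\neq0$, and the recent preprint \cite{O1} proves log abundance in all dimensions.

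Over $\Fp$ the case $\nu=0$ is immediate, since numerically trivial divisors are torsion. We settle the next case, in every dimension, for non-uniruled varieties.

\begin{thm}\label{t-main}
Let $X$ be a normal projective variety over $\Fp$ which is not uniruled. Let $B\ge0$ be a $\Q$-divisor such that $K_X+B$ is $\Q$-Cartier and nef. If $\nu(K_X+B)\le 1$, then $\kappa(K_X+B)\ge0$.
\end{thm}

The proof uses neither resolution of singularities nor the minimal model program. It gives the following more general result.

\begin{thm}\label{t-general}
Let $X$ be a normal projective variety over an algebraically closed field $k$ of characteristic $p>0$, and let $L$ be a nef Cartier divisor with $\nu(L)=1$. Assume that

$\bullet$ there is a $\Q$-divisor $B\ge 0$ such that $K_X+B$ is $\Q$-Cartier and $K_X+B\equiv aL$ for some $a\in\Q$, and

$\bullet$ $X$ is not covered by $L$-trivial rational curves.

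\noindent Then the pullback of $L$ to some generically finite cover of $X$ is numerically equivalent to an effective $\Q$-divisor. If $X$ is $\Q$-factorial, this holds on $X$ itself. If $k=\Fp$, then $\kappa(L)\ge0$.
\end{thm}

Taking $a=0$ we get

\begin{cor}\label{c-cy}
Let $X$ be a normal projective non-uniruled variety over $\Fp$ such that $K_X$ is $\Q$-Cartier and $K_X\equiv0$. Then every nef Cartier divisor $L$ with $\nu(L)=1$ has $\kappa(L)\ge0$.
\end{cor}

These results fall short of abundance: we produce one effective divisor and do not show that it moves. We also say nothing about $\nu\ge2$, or about uniruled varieties covered by $L$-trivial rational curves (see Remark \ref{r-sharp}).

\subsection*{Seshadri constants in positive characteristic}
In characteristic zero, Ein, K\"uchle and Lazarsfeld \cite{EKL} bound Seshadri constants at very general points by differentiating a family of divisors along its parameter space. In characteristic $p$ this breaks down, because the relevant families may be inseparable; see \cite{Ro} for recent work in dimensions two and three. We replace differentiation with the trace of Frobenius, at the price of a condition on the canonical divisor. Below, $\eps(G)$ is the moving Seshadri constant of $G$ at a very general point (see \ref{ss-jets}).

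\begin{thm}\label{t-sesh}
For each $r\ge 1$ there is a constant $C_r$ with the following property. Let $Z$ be a normal projective variety of dimension $r$ over an uncountable algebraically closed field of characteristic $p>0$. Let $G_0$ be an ample $\Q$-Cartier $\Q$-divisor, and let $G$ be a $\Q$-divisor such that $G-G_0$ and $G-K_Z$ are $\Q$-linearly equivalent to effective divisors. Then a very general point of $Z$ lies on a subvariety $V$ of positive dimension with
\[
G_0^{\dim V}\cdot V\le C_r\max\{1,\eps(G)\}^r .
\]
\end{thm}

\subsection*{The method and its sources}
Suppose Theorem \ref{t-general} fails. We descend $L$ to the base $Y$ of its nef reduction and consider the $\PP^1$-bundle $Z=\PP(L_1\oplus L_2)$ over $Y\times Y$, where $L_1,L_2$ are the two pullbacks of $L$. For a suitable polarization, every positive-dimensional subvariety through a very general point of $Z$ has large degree. So many jets are separated at such a point, by Theorem \ref{t-sesh}. Over the diagonal the bundle is trivial, and far fewer jets are separated there. Hence a Wronskian vanishes to high order over the diagonal, which its degree does not allow.

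The plan of working on this bundle, and of comparing a general point with the diagonal by means of a determinant, comes from the characteristic zero proof of nonvanishing in \cite{O1}. What is added here is Theorem \ref{t-sesh}, the treatment of the nef reduction without a canonical bundle formula, a numerical argument excluding families of correspondences, and a Wronskian form of the comparison which needs no semipositivity of the cotangent sheaf. In Section \ref{s-sesh}, the pigeonhole argument is that of \cite{EKL}, the use of the trace to separate jets follows \cite{MS}, and the idea of improving a linear system by adding one canonical divisor at a time goes back to the Siu--P\u aun proof of invariance of plurigenera \cite{Pa}.

\section{Preliminaries}

The ground field $k$ is algebraically closed of characteristic $p>0$. Varieties are integral. Divisors on a normal variety are Weil divisors unless stated otherwise, and their sections may be computed on the smooth locus. We often omit pullback signs for Cartier divisors. A $\Q$-divisor is \emph{$\Q$-effective} if some positive multiple has a nonzero section.

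\subsection{The Hodge index theorem}\label{ss-hodge}
Let $V$ be a projective variety of dimension $v\ge2$ and $A$ an ample divisor. The form $M\cdot M'\cdot A^{v-2}$ on $N^1(V)$ is nondegenerate, with exactly one positive eigenvalue \cite[Corollary 7.4]{Kl}. We use three consequences.

(1) Complete intersection curves span $N_1(V)$.

(2) If $M\not\equiv0$ and $M'$ are nef, $H$ is nef and big, and $M\cdot M'\cdot H^{v-2}=0$, then $M'\equiv cM$ for some $c$. Indeed, writing $H$ as ample plus effective we may assume $H$ is ample, and orthogonal classes in the closed positive cone are proportional.

(3) If $L$ is nef with $\nu(L)=1$, then $L^2\cdot S=0$ for every surface $S\subseteq V$, because $S$ is a component of a complete intersection. Thus all intersection numbers involving $L^2$ vanish.

\subsection{Potentially effective divisors}
We call a Cartier divisor $L$ on a projective variety $V$ \emph{potentially effective} if there is a generically finite surjective morphism $f\colon W\to V$ from a projective variety such that $f^*L$ is numerically equivalent to a nonnegative rational multiple of an effective Cartier divisor. This property is preserved by surjective pullback and descends along generically finite morphisms.

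\begin{lem}\label{l-pot}
Let $V$ be normal. Assume $L$ is potentially effective after an algebraically closed extension of $k$. Then it is potentially effective over $k$. If $V$ is $\Q$-factorial, then $L$ is numerically equivalent to an effective $\Q$-divisor. If $k=\Fp$, then $\kappa(L)\ge0$.
\end{lem}
\begin{proof}
Spread out the cover and the effective divisor over a $k$-variety and take a general closed fibre. Numerical triviality specializes, so we get $f\colon W\to V$ and $f^*L\equiv D\ge0$ over $k$. If $V$ is $\Q$-factorial, then $(\deg f)L\equiv f_*D$ by the projection formula and \ref{ss-hodge}(1). If $k=\Fp$, then $f^*L\sim_\Q D$ since numerically trivial line bundles are torsion \cite{Ke}, and we push forward.
\end{proof}

\subsection{Rational curves}
We say $V$ is \emph{covered by $L$-trivial rational curves} if there is a dominant family of rational curves of $L$-degree zero on $V$. This is unaffected by algebraically closed extensions of $k$.

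\begin{lem}\label{l-mm}
Let $V$ be a normal projective variety of dimension $v$ with an ample divisor $A$.

$(1)$ If $K_V\cdot A^{v-1}<0$, then $V$ is uniruled.

$(2)$ If $v\geq 2$, $L$ is a nef Cartier divisor with $\nu(L)=1$, and $K_V\cdot L\cdot A^{v-2}<0$, then $V$ is covered by $L$-trivial rational curves.
\end{lem}
\begin{proof}
We may assume $k$ is uncountable. Let $C$ be a curve in the smooth locus with $K_V\cdot C<0$, and let $M$ be nef. By the Miyaoka--Mori theorem \cite{MM}, \cite[II.5.8]{Ko}, every point of $C$ lies on a rational curve $R$ with
\[
M\cdot R\le 2v\,\frac{M\cdot C}{-K_V\cdot C}.
\]
This gives (1). For (2), take $M=L$, and let $C$ be a general complete intersection of class proportional to $(L+tA)\cdot A^{v-2}$. For small $t>0$ the bound is less than $1$, so $L\cdot R=0$.
\end{proof}

\subsection{Inseparable base change}
We need the following result on varieties over nonclosed fields.

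\begin{thm}[{\cite[Theorem 4.2]{Ta}}]\label{t-tanaka}
Let $F$ be a normal projective variety over a field $K$ with $H^0(\OO_F)=K$. Let $F'$ be the normalization of $(F_{\bar K})_{\rm red}$. If $F_{\bar K}$ is not normal, then the pullback of $K_F$ is linearly equivalent to $K_{F'}+C$ for a nonzero effective divisor $C$.
\end{thm}

\subsection{Jets}\label{ss-jets}
Let $k$ be uncountable and let $V$ be a normal projective variety of dimension $v$. A space of sections \emph{separates $j$-jets} at a smooth point $y$ if it surjects onto $\OO_y/\mm_y^{j+1}$. This is an open condition on $y$. If two spaces separate $j$-jets and $j'$-jets, then the span of their products separates $(j+j')$-jets. For a big $\Q$-divisor $G$ put
\[
\eps(G)=\sup\{\,j/l \mid H^0(lG)\text{ separates $j$-jets at some smooth point}\,\}.
\]
This is a positive real number. If $G$ is ample, it is the usual Seshadri constant at a very general point $y$ \cite[Section 5.1]{La}, \cite{MS}. So in this case, for every prime divisor $D$,
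\begin{equation}\label{e-sesh}
G^{v-1}\cdot D\ge\eps(G)^{v-1}\mult_yD .
\end{equation}
To compute determinants of jet bundles we use the following formula. If $\mathcal N$ is locally free of rank $e$, then
\begin{equation}\label{e-det}
c_1\Big(\bigoplus_{i=0}^t\operatorname{Sym}^i\mathcal N\Big)=\binom{t+e}{e}\frac{t}{e+1}\,c_1(\mathcal N).
\end{equation}

\section{Seshadri constants}\label{s-sesh}

In this section $k$ is uncountable and $Z$ is a normal projective variety of dimension $r$. In each argument, all divisors lie in the $\Q$-span of finitely many fixed divisors, one of which is $K_Z$. Let $\Sigma$ be the set of smooth points $y$ such that any integral divisor in this span which separates $j$-jets at some smooth point does so at $y$. Taking $j=0$, any such divisor with a nonzero section has a section not vanishing at $y$. The complement of $\Sigma$ is a countable union of proper closed subsets. In particular, $\Sigma$ is dense in every subvariety which meets it.

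\subsection{Adding the canonical divisor}

\begin{lem}\label{l-trace}
Let $D$ be a big integral divisor, let $y,z\in\Sigma$, and let $\alpha\ge0$ and $\beta>r+1$. Suppose there are a positive integer $l$, a section $u$, and a space of sections $S$ with $uS\subseteq H^0(lD)$, such that

$\bullet$ $\ord_yu<l$,

$\bullet$ $S$ separates $\lceil l\beta\rceil$-jets at $y$, and

$\bullet$ every member of $uS$ has order at least $l\alpha$ at $z$.

\noindent Then the sections of $K_Z+D$ of order at least $\alpha-r-1$ at $z$ separate $\lceil\beta-r-1\rceil$-jets at $y$.
\end{lem}
\begin{proof}
For a power $q$ of $p$, the trace of Frobenius on the smooth locus gives a map
\[
\Tr\colon H^0(K_Z+qD)\to H^0(K_Z+D).
\]
Locally at a smooth point it is additive, satisfies $\Tr(f^qg)=f\Tr(g)$, and extracts the coefficient of $(x_1\cdots x_r)^{q-1}$ in the monomial basis of $\OO$ over $\OO^q$. Since $\mm^{q(j+r)}\subseteq(\mm^{[q]})^{j+1}$, we have
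\begin{equation}\label{e-trace}
\Tr(\mm^{q(j+r)})\subseteq\mm^{j+1}\qquad\text{for } j\ge0 .
\end{equation}
Moreover, if $\ord f<q$, then $f\notin\mm^{[q]}$, so $g\mapsto\Tr(fg)$ is surjective on the local ring.

As $D$ is big, $K_Z+hD$ has a nonzero section for every $h\gg0$. Fix a large $i_0$ and put $i=\lfloor q/l\rfloor-i_0$, so that $il/q\to1$ as $q\to\infty$. Choose $\sigma\in H^0(K_Z+(q-il)D)$ not vanishing at $y$, and consider $\Tr(\sigma u^iS^i)$, where $S^i$ is the span of $i$-fold products.

Let $j=\lceil\beta-r-1\rceil$. Then $j+r<\beta$, so $S^i$ surjects onto $\OO_y/\mm_y^{q(j+r)}$ when $q$ is large. Since $\ord_y(\sigma u^i)<q$, the space $\Tr(\sigma u^iS^i)$ separates $j$-jets at $y$, by \eqref{e-trace}. The members of $\sigma u^iS^i$ have order at least $il\alpha$ at $z$. So \eqref{e-trace} also gives the required vanishing at $z$ when $q$ is large.
\end{proof}

\begin{cor}\label{c-eff}
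If $P$ is a big $\Q$-divisor with $\eps(P)>r+1$, then $K_Z+P$ is $\Q$-effective.
\end{cor}
\begin{proof}
Take $u=1$ and $\alpha=0$ in Lemma \ref{l-trace}. We see that if $D$ is integral and big with $\eps(D)>r+1$, then $K_Z+D$ is big and $\eps(K_Z+D)\ge\eps(D)-r-1$. Choose $h$ with $hP$ integral and apply this $h$ times, starting from $hP$. It follows that $hK_Z+hP$ is big.
\end{proof}

\subsection{Multiplicities along base loci}
From now on $G$ and $G_0$ are as in Theorem \ref{t-sesh}. Fix $z\in\Sigma$ and put
\[
\eps=\eps(G),\qquad \delta=\min\{1,\eps/(r+1)\}.
\]
For $t>0$, let $\Bs_t$ be the common zero set, in the smooth locus, of all sections $u\in H^0(lG)$ with $\ord_zu\ge lt$, where $l$ varies.

\begin{lem}\label{l-mult}
Let $t\ge\eps$ and $y\in\Sigma\cap\Bs_t$. If $u\in H^0(l_0G)$ satisfies $\ord_zu\ge10tl_0$, then $\ord_yu\ge\delta l_0$.
\end{lem}
\begin{proof}
Let $a>0$ be rational and let $\alpha,\beta\ge0$. Call $(a,\alpha,\beta)$ \emph{admissible} if, for some $l$, the sections of $laG$ of order at least $l\alpha$ at $z$ separate $\lceil l\beta\rceil$-jets at $y$. Admissible triples are closed under sums, under positive rational multiples, and under decreasing $\alpha$ or $\beta$. The triple $(1,0,\eps/2)$ is admissible. Put
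\[
\alpha^*=\sup\{\,\alpha\mid(1,\alpha,\eps/4)\text{ is admissible}\,\}.
\]
Then $\alpha^*\le t$ because $y\in\Bs_t$.

Assume $\ord_yu<\delta l_0$. Choose a rational number $\theta\ge1/\delta$ with $\theta\ord_yu<l_0$. Note that $\theta\ge1$ and $r+1\le\theta\eps\le\theta t$. Fix a rational number $a$ such that $D=(a+\theta)G$ is integral and $a\eps/4>r+1$.

Let $(1,\alpha,\eps/4)$ be admissible. For $l$ sufficiently divisible, apply Lemma \ref{l-trace} to $u^{l\theta/l_0}$ and to the space of sections of $laG$ of order at least $la\alpha$ at $z$. Some multiple of $G-K_Z$ has a section not vanishing at $y$. So we can replace $K_Z$ with $G$ in the conclusion of that lemma, and find that
\[
(a+\theta+1,\ a\alpha+9\theta t,\ a\eps/4-r-1)
\]
is admissible. Now add $6\theta\,(1,0,\eps/2)$. The first entry becomes $a+7\theta+1\le a+8\theta$, and the third becomes at least $(a+8\theta)\eps/4$. Therefore
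\[
a\alpha+9\theta t\le(a+8\theta)\alpha^*.
\]
Since $a$ and $\theta$ do not depend on $\alpha$, we may let $\alpha\to\alpha^*$. We get $9t\le8\alpha^*\le8t$, a contradiction.
\end{proof}

\subsection{Subvarieties of small degree}

\begin{proof}[Proof of Theorem \ref{t-sesh}]
\emph{Step 1.} We show that $z$ is not an isolated point of $\Bs_t$ when $t>\eps$. Suppose it is. Then for some $l$, the sections of $lG$ of order at least $lt$ generate an $\mm_z$-primary ideal $\aaa\subset\OO_z$. Choose $l_1$ such that $H^0(l_1G)$ surjects onto $\OO_z/\aaa$. As $lG$ also has a section not vanishing at $z$, each $\aaa^i/\aaa^{i+1}$ with $i<h$ is spanned by sections of $(hl+l_1)G$. So this divisor separates $(\lceil hlt\rceil-1)$-jets at $z$. Letting $h\to\infty$ gives $\eps\ge t$, a contradiction.

\medskip
\emph{Step 2.} Put $t_i=2\cdot10^i\eps$. Choose irreducible components $V_i$ of $\Bs_{t_i}$ such that $z\in V_0\subseteq V_1\subseteq\dots\subseteq V_r$. They have positive dimension by Step 1, so two consecutive ones coincide. Thus there are a number $t$ with $\eps<t\le2\cdot10^{r-1}\eps$, and a subvariety $V\ni z$ of dimension $v\ge1$, such that $V$ is the closure of a component of both $\Bs_t$ and $\Bs_{10t}$.

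Let $e=r-v$, and let $(\OO,\mm)$ be the local ring of $Z$ at the generic point of $V$. Since $\Sigma$ is dense in $V$, Lemma \ref{l-mult} shows that
\begin{equation}\label{e-force}
u\in H^0(lG),\quad\ord_zu\ge10tl\quad\Longrightarrow\quad u\in\mm^{\lceil l\delta\rceil}.
\end{equation}

\medskip
\emph{Step 3.} We construct many sections which are linearly independent modulo a power of $\mm$. Fix a sufficiently divisible $l$, so that the sections in \eqref{e-force} generate an ideal $\aaa\subset\OO$ containing some power $\mm^b$. (If $V=Z$, then $\aaa=\mm=0$.) Since $G_0$ is ample and $G-G_0$ is $\Q$-effective, there is $l_1$ such that each of $\OO,\mm,\dots,\mm^b$ is generated by sections of $l_1G$.

Let $x=hl$ with $h$ large, and let $j=\lceil x\delta\rceil$. Then $\aaa^h\subseteq\mm^j$. Filter $\OO/\mm^j$ by the images of the ideals $\aaa^i\mm^{i'}+\aaa^{i+1}$, for $0\le i<h$ and $0\le i'\le b$. Each successive quotient is a $k(V)$-vector space spanned by sections of $(x+l_1)G$. Choosing bases of all these quotients gives sections $w_1,\dots,w_\ell$, where
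\[
\ell=\operatorname{length}\OO/\mm^j\ge(x\delta)^e/e!.
\]
Next, using $G_0$ again, choose $(G_0^v\cdot V)x^v/v!+o(x^v)$ sections $\rho_i$ of $xG$ whose restrictions to $V$ are linearly independent. By considering the filtration, the products $\rho_iw_{i'}\in H^0((2x+l_1)G)$ are linearly independent over $k$ modulo $\mm^j$.

\medskip
\emph{Step 4.} By \eqref{e-force}, no nontrivial combination of these products has order at least $10t(2x+l_1)$ at $z$. So their number is at most $(20tx)^r/r!+o(x^r)$. Hence
\[
\delta^e\,G_0^v\cdot V\le(20t)^r\le(4\cdot10^r\eps)^r .
\]
As $\delta\ge\min\{1,\eps\}/(r+1)$, we can take $C_r=(4\cdot10^r(r+1))^r$.
\end{proof}

\section{The nef reduction}

The base of the nef reduction need not have a good birational model. We show that its canonical divisor is nevertheless nonpositive for a degree function which is defined using $X$.

\begin{prop}\label{p-nefred}
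Let $X$ and $L$ be as in Theorem \ref{t-general}, with $k$ uncountable. Assume $L$ is not potentially effective. Then there are a normal projective variety $Y$ of dimension $m\ge2$ and a nef Cartier divisor $L_Y$ with $\nu(L_Y)=1$ such that

$(1)$ $L_Y$ is not potentially effective, and

$(2)$ no $L_Y$-trivial curve passes through a very general point of $Y$.

\noindent Moreover, there are linear functions $\delta_0,\delta_1$ on $\operatorname{Cl}(Y)_\Q$, nonnegative on effective divisors, such that

$(3)$ $\delta_1(L_Y)=0$ and $\delta_1(K_Y)\le0$, and

$(4)$ for each ample $H$ there is a constant $C$ such that all but finitely many prime divisors $D$ satisfy
\[
H^{m-1}\cdot D\le C\delta_0(D),\qquad L_Y\cdot H^{m-2}\cdot D\le C\delta_1(D).
\]
\end{prop}
\begin{proof}
\emph{Step 1.} Let $A$ be an ample Cartier divisor on $X$. By \cite[Theorem 2.9]{CTX}, there are a dense open set $X^0\subseteq X$ and a proper morphism $g\colon X^0\to Y^0$, with $g_*\OO_{X^0}=\OO_{Y^0}$, having the following properties: $L$ is numerically trivial on a very general fibre, and every $L$-trivial curve through a very general point is contracted. Put $m=\dim Y^0$, $n=\dim X$ and $d=n-m$. Then $m\ge1$. Shrinking $Y^0$, we may assume that $g$ is flat with irreducible fibres, and that $L$ is numerically trivial on each of them.

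Let $Y$ be a projective model of $Y^0$ and let $X'\subset X\times Y$ be the closure of the graph of $g$. Let $Y_1\subseteq X'$ be the closure of a closed point of the generic fibre. By flattening and then normalizing the base, we may assume that $Y$ is normal and that both $g\colon X'\to Y$ and $Y_1\to Y$ are flat. Shrink $Y^0$ so that it is open in $Y$. Let $H$ be ample on $Y$.

\medskip
\emph{Step 2.} We descend $L$. Let $b$ be the degree of the finite flat map $Y_1\to Y$, and let $L_Y$ be the norm of $L|_{Y_1}$. We claim that $g^*L_Y\equiv bL$ on $X'$. This is clear if $d=0$.

Otherwise, let $\Gamma\subseteq Y$ be a curve meeting $Y^0$, and let $X_\Gamma\subseteq X'$ be the closure of $g^{-1}(\Gamma\cap Y^0)$. On $X_\Gamma$ we have $g^*H\cdot L\cdot A^{d-1}=0$, so $L\equiv c\,g^*H$ there, by \ref{ss-hodge}(2). Every component of $Y_1\times_Y\Gamma$ lies in $X_\Gamma$, hence $L_Y\cdot\Gamma=bc\,H\cdot\Gamma$. Thus $g^*L_Y-bL$ has degree zero on every curve meeting $X^0$. The claim follows from \ref{ss-hodge}(1).

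Replace $L$ with $bL$. Then $L_Y$ is nef with $\nu(L_Y)=1$, and (1) holds. In particular $m\ge2$, as otherwise $L_Y$ would be ample. If $L_Y\cdot\Gamma=0$, then $L$ is numerically trivial on $X_\Gamma$, and this gives (2).

\medskip
\emph{Step 3.} We define the degree functions. By flatness, there is a smooth open set $U\subseteq X$, with complement of codimension at least two, on which $g$ is a flat morphism to the smooth locus of $Y$. So a Weil divisor $D$ on $Y$ has a pullback $D_X$ on $X$, compatibly with linear equivalence. Put
\[
\delta_0(D)=D_X\cdot A^{n-1},\qquad\delta_1(D)=D_X\cdot L\cdot A^{n-2}.
\]
By the projection formula, $\delta_1(L_Y)=L^2\cdot A^{n-2}=0$.

Since $A$ is big on $X'$, we have $cA-g^*H\sim_\Q E\ge0$ for some $c>0$. For all but finitely many prime divisors $D$, the closure $D'$ of $g^{-1}(D\cap Y^0)$ is a prime divisor not contained in $\Supp E$. Replacing one factor at a time, we get
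\[
c^{m-2}\delta_1(D)\ge L\cdot(g^*H)^{m-2}\cdot A^d\cdot D'\ge L_Y\cdot H^{m-2}\cdot D .
\]
The same argument applies to $\delta_0$. This proves (4).

\medskip
\emph{Step 4.} We show that $g$ is separable. We may assume $d>0$. The generic fibre $F$ is normal and $K_F+B|_F\equiv0$. If $F$ is not geometrically normal, then Theorem \ref{t-tanaka} gives $K_{F'}\cdot A^{d-1}<0$. Then $F'$ is uniruled by Lemma \ref{l-mm}, so $X$ is covered by $L$-trivial rational curves, a contradiction.

\medskip
\emph{Step 5.} Finally we show $\delta_1(K_Y)\le0$. Let $\mathcal F\subset T_X$ be the sheaf of derivations which kill $k(Y)$. It is saturated, and closed under brackets and $p$-th powers. By Step 4, the injection $T_U/\mathcal F\to g^*T_Y$ is generically an isomorphism. Hence $K_X+c_1(\mathcal F)-(K_Y)_X$ is an effective class.

Write $\gamma=L\cdot A^{n-2}$, and note that $K_X\cdot\gamma=-B\cdot\gamma\le0$. Assume $\delta_1(K_Y)>0$. Then $c_1(\mathcal F)\cdot\gamma>0$. The quotient $\rho\colon X\to X/\mathcal F$ is a finite morphism to a normal projective variety, through which Frobenius factors. By Ekedahl's formula \cite{Ek},
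\[
\rho^*K_{X/\mathcal F}\sim K_X-(p-1)c_1(\mathcal F),
\]
and this has negative degree on $\gamma$. Both $pL$ and $pA$ descend to $X/\mathcal F$. By Lemma \ref{l-mm}, $X/\mathcal F$ is covered by rational curves on which the descent of $pL$ is trivial. Their images cover the Frobenius twist of $X$, which is a contradiction.
\end{proof}

\section{A $\PP^1$-bundle over the square}\label{s-bundle}

In this section $Y$ is as in Proposition \ref{p-nefred}, and we write $L$ for $L_Y$. Only properties (1) and (2) are used. Fix an ample Cartier divisor $H$ on $Y$. For a divisor $D$ on $Y$, we denote its two pullbacks to $Y\times Y$ by $D_1$ and $D_2$. Put $\Lambda=L_1+L_2$ and $\bar H=H_1+H_2$. Let
\[
\pi\colon Z=\PP(\OO(L_1)\oplus\OO(L_2))\to Y\times Y
\]
be the bundle of rank one quotients. Its tautological class $\xi$ is nef. There are disjoint sections $Z_1\sim\xi-L_1$ and $Z_2\sim\xi-L_2$.

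Call a point of $Y\times Y$ \emph{good} if neither of its coordinates lies on an $L$-trivial curve. Very general points are good. We use property (1) in the following form:

\medskip
$(*)$ \emph{if $W\to Y$ is surjective and generically finite, then an effective $\Q$-Cartier divisor on $W$ which is numerically equivalent to a multiple of $L$ is zero.}

\subsection{Correspondences}

\begin{lem}\label{l-dim}
Let $W\subseteq Y\times Y$ be a subvariety containing a good point, and let $\nu=\nu(\Lambda|_W)$. Then $\nu\le2$ and $\dim W\le m\nu$. If $\nu=1$ and $L_i|_W\not\equiv0$, then the $i$-th projection of $W$ is generically finite onto its image.
\end{lem}
\begin{proof}
We have $\nu\le2$ by \ref{ss-hodge}(3), and the case $\nu=2$ is trivial. Every curve through a good point has positive $\Lambda$-degree, which settles the case $\nu=0$. Let $\nu=1$, and say $L_1|_W\not\equiv0$. Then $L_2\equiv cL_1$ on $W$, by \ref{ss-hodge}(2). So $\Lambda$ is numerically trivial on the fibres of the first projection. Hence the good point is isolated in its fibre.
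\end{proof}

\begin{lem}\label{l-rigid}
A very general point of $Z$ does not lie on an $m$-dimensional closed subvariety which is disjoint from $Z_1\cup Z_2$ and dominates both factors of $Y\times Y$.
\end{lem}
\begin{proof}
\emph{Step 1.} Assume otherwise. The Hilbert scheme has countably many components. So there is a flat family of such subvarieties, over an irreducible base, whose union is dense in $Z$. Pick a member whose image in $Y\times Y$ contains a good point, and a second member with a different image. Join them by a curve in the base. Compactifying, normalizing, and taking the Stein factorization, we get a normal projective variety $\mathcal V$ of dimension $m+1$, a morphism $\mathcal V\to Z$, and a morphism $f\colon\mathcal V\to T$ with connected fibres onto a smooth curve.

The image of $\mathcal V$ in $Y\times Y$ has dimension $m+1$ and contains a good point. The Cartier divisor
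\[
\Xi=(Z_2-Z_1)|_{\mathcal V}\sim L_1-L_2
\]
is supported in finitely many fibres of $f$. Let $A$ be ample on $\mathcal V$ and let $F$ be a general fibre. Since $L_1\sim L_2$ on $F$, we have $L_1\cdot L_2\cdot A^{m-2}\cdot F=0$. By nefness,
\begin{equation}\label{e-comp}
L_1\cdot L_2\cdot A^{m-2}\cdot S=0\quad\text{for every component $S$ of every fibre.}
\end{equation}

\medskip
\emph{Step 2.} We show that $\Xi$ is a rational combination of fibres. Fix $t\in T$. Take the part of $\Xi$ over $t$ and subtract a multiple of the fibre, so as to get a $\Q$-Cartier divisor $E\ge0$ whose support is not the whole fibre. On this fibre $E\equiv L_1-L_2$. Suppose $E\ne0$.

The first projection and $f$ define a generically finite morphism $\mathcal V\to Y\times T$. Let $h\colon\mathcal V\to\mathcal V'$ be the birational part of its Stein factorization. If $\Gamma$ is a curve over $t$ contracted by $h$, then $E\cdot\Gamma=-L_2\cdot\Gamma\le0$. So $\Gamma$ is either contained in $\Supp E$ or disjoint from it. As the fibres of $h$ are connected, $\Supp E$ is a union of such fibres.

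Thus $h(\Supp E)$ is a nonempty proper closed subset of the connected fibre $\mathcal V'_t$. Some component of $\mathcal V'_t$ meets this subset without being contained in it. Let $S\subset\mathcal V$ be its birational transform. Then $E|_S$ is effective and nonzero. Moreover, the first projection $S\to Y$ is surjective and generically finite, because $\mathcal V'_t\to Y$ is finite. By \eqref{e-comp} and \ref{ss-hodge}(2), $E|_S$ is numerically a multiple of $L_1|_S$. This contradicts $(*)$.

\medskip
\emph{Step 3.} Now $L_1\equiv L_2+cF$ for some $c$. Squaring gives $c\,L_2\cdot F\cdot A^{m-1}=0$, so $c=0$. Hence $\nu(\Lambda|_{\mathcal V})=1$. This contradicts Lemma \ref{l-dim}, applied to the image of $\mathcal V$.
\end{proof}

\subsection{Degrees of subvarieties}
For a positive integer $N$, define ample $\Q$-divisors on $Y$ and on $Z$ by
\begin{equation}\label{e-pol}
P=N^{-1}H+N^{m-1}L,\qquad G_0=P_1+P_2+N\xi .
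\end{equation}
The scaling is chosen so that $P^m$ stays bounded as $N\to\infty$.

\begin{prop}\label{p-degree}
Every positive-dimensional subvariety $V$ through a very general point of $Z$ satisfies $G_0^{\dim V}\cdot V\ge N$.
\end{prop}
\begin{proof}
Expand the left hand side in the nonnegative integers $\bar H^a\cdot\Lambda^b\cdot\xi^c\cdot V$. The coefficient of such a term is at least $N^{mb+2c-\dim V}$. So it is enough to find a nonzero term with $mb+2c>\dim V$.

Let $W=\pi(V)$ and $\nu=\nu(\Lambda|_W)$. Then $\dim W\le m\nu$ by Lemma \ref{l-dim}. If $V=\pi^{-1}W$, take $(b,c)=(\nu,1)$. If $\dim V=\dim W<m\nu$, take $(b,c)=(\nu,0)$. There remains the case $\dim V=\dim W=m\nu$, where $\nu\in\{1,2\}$. We show that the term with $(b,c)=(\nu,1)$ is nonzero. Assume it vanishes. Note that $V\not\subseteq Z_1\cup Z_2$.

First let $\nu=1$, and say $L_1|_V\not\equiv0$. By Lemma \ref{l-dim}, the first projection $V\to Y$ is surjective and generically finite. By \ref{ss-hodge}(2), both $L_2$ and $\xi$ are numerically multiples of $L_1$ on $V$. So $V$ is disjoint from $Z_1\cup Z_2$, by $(*)$. Then $L_2\sim L_1$ on $V$, so $V$ also dominates the second factor. This contradicts Lemma \ref{l-rigid}.

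Now let $\nu=2$, so that $W=Y\times Y$. Our assumption implies
\[
(L_1\cdot\xi\cdot H_1^{m-2})\cdot(L_2\cdot H_2^{m-1})\cdot V=0 .
\]
The class $L_2\cdot H_2^{m-1}$ is numerically a positive multiple of a fibre of the second projection. Let $V'$ be a component of a general fibre of the second projection of $V$. Then $V'$ is generically finite over the first factor, is not contained in $Z_1\cup Z_2$, and satisfies $L_1\cdot\xi\cdot H_1^{m-2}\cdot V'=0$. So on $V'$ we have $\xi\equiv cL_1$ and $L_2\sim0$. By $(*)$, both $Z_1$ and $Z_2$ restrict to zero on $V'$. Thus $L_1|_{V'}\sim0$, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{t-main} and \ref{t-general}}

\begin{proof}[Proof of Theorem \ref{t-general}]
By Lemma \ref{l-pot}, we may assume $k$ is uncountable, and it is enough to show that $L$ is potentially effective. Assume it is not. Take $Y,\delta_0,\delta_1$ from Proposition \ref{p-nefred}, and use the notation of Section \ref{s-bundle}. Choose $H$ so that $H-K_Y$ is big. Put $r=\dim Z=2m+1$.

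Throughout, $N$ is large. The letters $C$ and $c$ denote positive constants, possibly different at different places, which depend only on $Y,L,H,\delta_0,\delta_1$.

\medskip
\emph{Step 1.} In this step we bound multiplicities on $Y$. Every positive-dimensional subvariety through a very general point has degree at least $N^m$ with respect to $NP=H+N^mL$. Apply Theorem \ref{t-sesh} on $Y$ with both divisors equal to $NP$. We get $\max\{1,N\eps(P)\}^m\ge N^m/C_m$, hence
\begin{equation}\label{e-round}
\eps(P)\ge c .
\end{equation}
Define $\deg=N\delta_1+N^{1-m}\delta_0$. By Proposition \ref{p-nefred}(3), and since $m\geq 2$,
\begin{equation}\label{e-degs}
\deg P\le C,\qquad 0\le\deg L\le C/N,\qquad\deg K_Y\le C/N .
\end{equation}
On the other hand, $P^{m-1}\equiv(m-1)N\,L\cdot H^{m-2}+N^{1-m}H^{m-1}$. So Proposition \ref{p-nefred}(4), \eqref{e-sesh} and \eqref{e-round} show that, for very general $y\in Y$,
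\begin{equation}\label{e-ord}
\ord_y\sigma\le C\deg D\quad\text{for every divisor $D$ and every }0\ne\sigma\in H^0(Y,D).
\end{equation}

\medskip
\emph{Step 2.} We construct a divisor on $Z$ with large Seshadri constant. By \eqref{e-round}, there is an integer $\lambda$, independent of $N$, with $(\lambda-1)\eps(P)>m+1$. Then $K_Y+\lambda P$ is $\Q$-effective by Corollary \ref{c-eff}. Put
\[
\Theta=K_Y+2\lambda P,\qquad G=\Theta_1+\Theta_2+N\xi .
\]
Then $\deg\Theta\le C$, and
\begin{equation}\label{e-G}
G=G_0+(\lambda-1)(P_1+P_2)+(K_Y+\lambda P)_1+(K_Y+\lambda P)_2 .
\end{equation}
So $G-G_0$ is $\Q$-effective. Since $K_Z\sim(K_Y)_1+(K_Y)_2+\Lambda-2\xi$, the divisor $G-K_Z$ is ample. Now Theorem \ref{t-sesh} and Proposition \ref{p-degree} give
\begin{equation}\label{e-large}
\eps(G)\ge cN^{1/r}.
\end{equation}

\medskip
\emph{Step 3.} In this step we show that few jets are separated over the diagonal. Let $l$ be sufficiently large and divisible, depending on $N$. Let $y\in Y$ be very general, and let $z\notin Z_1\cup Z_2$ be a point over $(y,y)$. We claim that there is an integer $T$, independent of $N,l,y,z$, such that
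\begin{equation}\label{e-few}
\dim\operatorname{coker}\big(H^0(Z,lG)\to\OO_z/\mm_z^{Tl}\big)\ge c\,l^r .
\end{equation}

Over the diagonal, $Z$ is isomorphic to $Y\times\PP^1$. Let $\Delta\simeq Y$ be the constant section through $z$, with ideal sheaf $\mathcal I$ in $Z$. On the smooth locus its conormal bundle has rank $m+1$ and determinant $K_Y$, and $G|_\Delta\sim_\Q2\Theta+NL$. Let $\mathcal E$ be the direct image of $\OO(lG)\otimes\OO_Z/\mathcal I^{l+1}$ under the first projection. Over the smooth locus of $Y$ it is locally free of rank $e=\binom{l+m+1}{m+1}$. By \eqref{e-det},
\[
\det\mathcal E\sim_\Q el\Big(2\Theta+NL+\frac{K_Y}{m+2}\Big).
\]
By \eqref{e-degs} and \eqref{e-ord}, there is a positive integer $b$, independent of $N,l,y$, such that every nonzero section of $\det\mathcal E$ has order at most $bel$ at $y$.

Next we show that $\mathcal E$ is generated at $y$ by global sections. The sections of $l(\lambda-1)(P_1+P_2)$ separate $l$-jets at $(y,y)$. The sections of $lG_0$ separate $l$-jets at $z$ along the fibre of $\pi$. The remaining terms of \eqref{e-G}, multiplied by $l$, have a section not vanishing at $z$. Taking products, we see that $H^0(lG)$ separates $l$-jets at $z$. The fibre of $\mathcal E$ at $y$ is a quotient of $\OO_z/\mm_z^{l+1}$, so generation follows.

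Put $j=2bl$. Let $\mathcal E'\subseteq\mathcal E$ be generated by those global sections which lie in $\mm_y^j\mathcal E$, and let $e'$ be its rank. Choose $e'$ generically independent sections of this kind, and complete them to a generic basis of $\mathcal E$ using further global sections. Their determinant is nonzero and has order at least $e'j$ at $y$. Hence $e'\le e/2$.

Write $\ell(i)$ for the length of $\OO_y/\mm_y^i$. By upper semicontinuity in the point, $(\mathcal E/\mathcal E')\otimes\OO_y/\mm_y^{2j}$ has length at least $(e-e')\ell(2j)$. The image of $H^0(\mathcal E)$ in this space has dimension at most $e\,\ell(j)$. So the cokernel of $H^0(\mathcal E)\to\mathcal E/\mm_y^{2j}\mathcal E$ has dimension at least
\[
\frac e2\,\ell(2j)-e\,\ell(j)\ \ge\ \frac e2\,\ell(j)\ \ge\ c\,l^{2m+1}.
\]
The first inequality holds for large $l$ because $\ell(2j)/\ell(j)\to2^m\ge4$. Finally, $\mathcal E/\mm_y^{2j}\mathcal E$ is a quotient of $\OO_z/\mm_z^{2j+l}$. This proves \eqref{e-few} with $T=4b+1$.

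\medskip
\emph{Step 4.} We form a Wronskian and bound its order from below. Let $\eta\in(0,1)$ be rational. By \eqref{e-large}, we have $\eps(\eta G)>2T$ once $N$ is large in terms of $\eta$. Take $l$ sufficiently large and divisible, and put
\[
t=2Tl,\qquad R=\binom{t+r}{r}\le Cl^r .
\]
Then there is an $R$-dimensional subspace $S\subseteq H^0(\eta lG)$ which separates $t$-jets at a general point. Let $\omega\neq0$ be the determinant of the map from $S\otimes\OO$ to the bundle of $t$-jets of $\eta lG$. By \eqref{e-det}, it is a section of
\begin{equation}\label{e-class}
R\Big(\eta lG+\frac t{r+1}K_Z\Big).
\end{equation}

Let $z$ be as in Step 3, and let $\kappa_i$ be the dimension of the cokernel of $S\to\OO_z/\mm_z^i$. By \eqref{e-G}, the divisor $(1-\eta)lG$ has a section not vanishing at $z$. So \eqref{e-few} gives $\kappa_i\ge cl^r$ for every $i\ge Tl$.

Choose a basis $\sigma_1,\dots,\sigma_R$ of $S$ adapted to the filtration by order at $z$. Near $z$ we have $\omega=\det(D^\alpha\sigma_h)$, up to a unit, where $D^\alpha$ runs over the Hasse derivatives with $|\alpha|\le t$. For $1\le i\le t$, the number of $h$ with $\ord_z\sigma_h\ge i$ exceeds the number of $\alpha$ with $|\alpha|\ge i$ by exactly $\kappa_i$. Therefore
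\begin{equation}\label{e-lower}
\ord_z\omega\ \ge\ \sum_h\ord_z\sigma_h-\sum_\alpha|\alpha|\ \ge\ \sum_{i=1}^t\kappa_i\ \ge\ c\,l^{r+1}.
\end{equation}
This holds at all but two points of $\pi^{-1}(y,y)$. So $\omega$ has order at least $cl^{r+1}$ along this fibre, for very general $y$.

\medskip
\emph{Step 5.} We derive a contradiction. Expand $\omega$ as a form in the two fibre coordinates of $\pi$, and choose a nonzero coefficient $\omega'$. This is a section on $Y\times Y$. By Step 4, it has order at least $cl^{r+1}$ at $(y,y)$. As $y$ is very general, the restriction $\sigma$ of $\omega'$ to $Y\times\{y\}$ is nonzero, and $\ord_y\sigma\ge cl^{r+1}$.

The class \eqref{e-class} has degree at most $R\eta lN$ on the fibres of $\pi$. Hence $\sigma$ is a section of a divisor
\[
D\sim R\Big(\eta l\,\Theta+\frac t{r+1}(K_Y+L)\Big)+iL\qquad\text{with }0\le i\le R\eta lN .
\]
By \eqref{e-degs}, $\deg D\le CRl(\eta+1/N)$. Now \eqref{e-ord} gives
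\[
c\,l^{r+1}\le\ord_y\sigma\le C(\eta+1/N)\,l^{r+1}.
\]
The constants do not depend on $\eta$, $N$ or $l$. Choosing first $\eta$ small and then $N$ large, we get a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main} and Corollary \ref{c-cy}]
If $\nu(K_X+B)=0$, then $K_X+B\equiv0$, so it is torsion because we work over $\Fp$. If $\nu(K_X+B)=1$, apply Theorem \ref{t-general} to a Cartier multiple of $K_X+B$. For the corollary, apply Theorem \ref{t-general} with $B=0$ and $a=0$.
\end{proof}

\begin{rem}\label{r-sharp}
Since Theorem \ref{t-general} allows arbitrary singularities, its condition on rational curves cannot simply be dropped. Over an uncountable algebraically closed field there is a smooth projective surface $Y$ with a divisor $L$ such that $L^2=0$ and $L\cdot\Gamma>0$ for every curve $\Gamma$ \cite{MSu}. This $L$ is not potentially effective. Let $X=\PP(\OO_Y\oplus\omega_Y)$. The two standard sections add up to $-K_{X/Y}$ and differ by the pullback of $K_Y$. So one of them, say $S$, satisfies $K_X+2S\sim0$, while the pullback of $L$ to $X$ is not numerically equivalent to an effective $\Q$-divisor. For lc pairs one expects the condition to be unnecessary. In our proof it is used only in Steps 4 and 5 of Proposition \ref{p-nefred}.
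\end{rem}

\end{document}
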